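\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\IS}{\mathcal{IS}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Combinatorial classes of dimension $d-2$]{Nested copies of the connectedness locus and combinatorial classes of dimension $d-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 3$, we construct an infinitely renormalizable polynomial $z^d+c$ whose rational lamination is shared by a continuum of polynomials of topological dimension at least $d-2$. These polynomials have only repelling cycles, and each is topologically conjugate to only finitely many of the others. Thus nested copies of the full connectedness locus can intersect in a set of large dimension. We also find a nest that does not shrink in the complexification of the Tricorn.
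\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cC_d$ be the set of monic centered polynomials of degree $d$ with connected Julia set. The parameters $c$ for which $p_c(z)=z^d+c$ belongs to $\cC_d$ form the multibrot set $\cM_d$.

\begin{definition}[Combinatorial Classes]
The \emph{rational lamination} $\lambda(f)$ of $f\in\cC_d$ is the equivalence relation on $\mathbb{Q}/\mathbb{Z}$ which records the external rays of $f$ that land together. The \emph{combinatorial renormalization locus} of a postcritically finite hyperbolic polynomial $f_*$ is
$$\cC(f_*)=\{f\in\cC_d:\lambda(f)\supset\lambda(f_*)\}.$$
If all cycles of $f$ in $\C$ are repelling, the \emph{combinatorial class} of $f$ consists of the maps $g\in\cC_d$ with only repelling cycles such that $\lambda(g)=\lambda(f)$.
\end{definition}

For $d=2$, the loci $\cC(f_*)$ are the baby Mandelbrot sets, possibly without their roots. Two basic questions can be asked about such copies: is each of them homeomorphic to its model, and does every nest of copies shrink to a point? In degree two, Douady and Hubbard answered the first question positively \cite{DH2}. The second is the core of the conjecture that the Mandelbrot set is locally connected, a proof of which has recently been announced \cite{MLC}.

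The first question has a negative answer once critical orbits interact. Inou proved that the straightening maps of \cite{IK} are typically discontinuous \cite{I}. Inou and Mukherjee showed the same for Tricorn-like sets, both in the multicorns \cite{IM1} and in the real cubic family \cite{IM2}. This paper is about the second question.

A finitely renormalizable polynomial with only repelling cycles is determined by its combinatorics; see \cite{AKLS} for the unicritical family, \cite{KvS} for the general case, and \cite{GP} for an extension allowing parabolic cycles. Henriksen showed that this fails for infinitely renormalizable cubics \cite{He} (for non-rigidity in the presence of attracting cycles, see \cite{Wa}). In his example the renormalizations are quadratic. The second critical point takes no part in them, and is merely captured by a small Julia set that is not locally connected. This does not decide whether copies of $\cC_d$ itself shrink, that is, loci $\cC(p_c)$ in which all $d-1$ critical points belong to one periodic small Julia set. We show that the intersection of a nest of such copies can have dimension at least $d-2$.

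\begin{theorem}[Large Unicritical Classes]\label{main}
For every $d\geq3$, there exist $c\in\cM_d$ and a continuum $\cE\subset\cC_d$ with the following properties.
\begin{enumerate}
\item All cycles of $p_c$ are repelling, and $\cE$ lies in the connected component of $p_c$ in the combinatorial class of $p_c$.
\item The topological dimension of $\cE$ is at least $d-2$.
\item Each map in $\cE$ is topologically conjugate on its Julia set to only finitely many maps in $\cE$.
\item There are centers $c_n\in\cM_d$, with periods tending to infinity, such that
$$\cC(p_{c_1})\supset\cC(p_{c_2})\supset\cdots\supset\cE\cup\{p_c\}.$$
\end{enumerate}
\end{theorem}

The elementary first half of the proof works in any family with two critical values.

\begin{theorem}[Polynomials with Two Critical Values]\label{shabat}
Let $S$ be a polynomial of degree $d$ with exactly two critical values in $\C$. Then there are invertible affine maps $A,B$ and a parameter $c\in\cM_d$ such that $p_c$ has only repelling cycles and $A\circ S\circ B$ lies in its combinatorial class. Both maps belong to every member of a nest $\cC(p_{c_n})$ whose periods tend to infinity.
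\end{theorem}

The complexification of the Tricorn is the connectedness locus of the biquadratic family $(z^2+a)^2+b$. Its centers of the form $z^4+c_n$ are bitransitive. Taking $S(z)=(z^2-1)^2$, we obtain the following.

\begin{corollary}[The Complexified Tricorn]
The biquadratic connectedness locus contains a nest of bitransitive combinatorial renormalization loci, with periods tending to infinity, that does not shrink to a point.
\end{corollary}

Straightening is bijective for primitive centers \cite{IK,SW}. Hence this nest pulls back to one that does not shrink in the complexification of each primitive Tricorn-like set of \cite{IM2}.

We do not prove a matching upper bound in Theorem~\ref{main}(2), and our choice of periods is not effective. The results do not decide the local connectivity of $\cM_d$, or the shrinking of nests in the Tricorn itself.

The construction starts from the Douady--Hubbard scheme of successive satellite bifurcations, which produces small Julia sets whose diameters do not tend to zero \cite{Mi2,So}. At each stage, we place all critical values but one on the parabolic point, and the remaining one in an attached Fatou component. The next bifurcation then puts all critical values in a single Fatou component. The combinatorics is therefore unicritical, although the critical points stay a definite distance apart. In the limit, the closure of the free critical orbit contains a continuum. Using near-parabolic renormalization, due to Inou and Shishikura \cite{IS} and adapted to satellites by Cheraghi and Shishikura \cite{CS}, we make this continuum move holomorphically over a ball of dimension $d-2$. The other critical values can then be moved along it independently. The idea of obtaining non-rigidity by moving a critical value along a non-trivial fiber is Henriksen's, and the passage from a moving set to parameter space follows \cite{BH}.

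The paper is arranged as follows. Section~\ref{prelim} collects background material and a local bifurcation lemma. In Section~\ref{two}, we build the sequence of parabolic maps. Section~\ref{limit} identifies the limiting combinatorial class and proves Theorem~\ref{shabat}. The holomorphic motion is constructed in Section~\ref{persistent}, and Section~\ref{moving} completes the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

Throughout, periods are exact, and a continuum is a non-empty compact connected set. Recall that $\cC_d$ is compact.

\subsection{External Rays}
We need two classical facts about a map $f\in\cC_d$; see \cite[\S18]{Mi1}, \cite[Expos\'e~VIII]{DH1} and \cite[Appendix~B]{GM}.

\begin{itemize}
\item[(D1)] Every rational ray lands, and periodic rays land at repelling or parabolic periodic points. Every repelling periodic point is the landing point of a periodic ray. All rays landing at a periodic point have the same period. At a point of period $k$ and multiplier $e^{2\pi i/q}$, this period is $kq$.
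\item[(D2)] Call a rational angle \emph{stable} for $f$ if the forward orbit of its landing point contains a repelling cycle and no critical point. The closed ray at a stable angle varies continuously near $f$, and its landing point varies analytically. In particular, the relation between two stable angles is the same for all maps of $\cC_d$ near $f$.
\end{itemize}

\subsection{Hyperbolic Components of Unicritical Type}

\begin{definition}
A hyperbolic map $f\in\cC_d$ is of \emph{unicritical type} and period $k$ if all its critical values lie in one Fatou component $U$ of period $k$. We write $a(f)$ for the attracting periodic point in $U$.
\end{definition}

By the Riemann--Hurwitz formula, $f^{-1}(U)$ is then connected, so all critical points lie in one periodic Fatou component. This property holds throughout the hyperbolic component $\cH\subset\cC_d$ of $f$. At the postcritically finite center of $\cH$, each Fatou component contains at most one critical point (see \cite{Mi3}). Hence the center has the form $p_c$, where $c$ is the center of a hyperbolic component $H$ of $\cM_d$ of period $k$. The rational lamination is constant on $\cH$, and we denote it by $\lambda(H)$.

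The following facts are standard \cite{Mi4,Sch,EMS}. Let $H\subset\cM_d$ be a hyperbolic component of period $k\geq2$. Its two \emph{characteristic angles} have period $k$, and the parameter rays at these angles bound the wake $W(H)\supset H$.

\begin{itemize}
\item[(W1)] A hyperbolic component $H'$ lies in $W(H)$ if and only if the characteristic angles of $H$ are equivalent under $\lambda(H')$.
\item[(W2)] For $c\in H$, the closed dynamical rays at the characteristic angles separate $a(p_c)$ from the rest of its cycle.
\item[(W3)] Every hyperbolic component in $W(H)$ other than $H$ lies in the wake of a satellite $H'$ of $H$. For each satellite $H'$, the period is a proper multiple of $k$, we have $W(H')\subset W(H)\setminus H$, and $\lambda(H')\supset\lambda(H)$.
\end{itemize}

\subsection{Satellite Bifurcations}
Let $g_s$ be a holomorphic family of germs, with $s$ near a point $s_0$ of a complex manifold. Suppose that $g_s$ has a fixed point with multiplier $\mu(s)$, where $\mu(s_0)=e^{2\pi i/q}$ and $q\geq2$. Suppose also that $g_{s_0}$ has exactly one cycle of attracting petals at this point. We move the fixed point to $0$, remove the non-resonant terms of degrees $2,\dots,q$, and rescale. This gives a coordinate $z$, holomorphic in $s$, in which
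\begin{equation}\label{normal}
G_s(z):=g_s^{\circ q}(z)=z\exp\left(\epsilon(s)-z^q+O(z^{q+1})\right),
\end{equation}
where $\epsilon=\log\mu^q$ and $\epsilon(s_0)=0$. For small $r>0$ and $j\in\mathbb{Z}/q\mathbb{Z}$, put
$$\Omega_j=\left\{0<|z|<r,\ \left|\arg z-2\pi j/q\right|<\pi/(4q)\right\}.$$
Every infinite orbit of $G_{s_0}$ converging to $0$ enters one of these sectors.

\begin{lemma}[Local Bifurcation]\label{local}
If $r$ is small and $s$ is close enough to $s_0$, the following hold.
\begin{enumerate}
\item If $\epsilon(s)\neq0$, the non-zero fixed points of $G_s$ near $0$ form one cycle of $g_s$ of period $q$, the \emph{bifurcating cycle}. Its multiplier extends holomorphically across $\{\epsilon=0\}$, and equals $1-q\epsilon(1+o(1))$ as $\epsilon\to0$.
\item If $\epsilon(s)$ is real and negative, every $G_s$-orbit starting in $\Omega_j$ converges to $0$.
\item If $\epsilon(s)$ is real and positive, $G_s$ has an attracting fixed point in $\Omega_j$, which attracts all of $\Omega_j$.
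\end{enumerate}
\end{lemma}

\begin{proof}
The non-zero fixed points are the $q$ solutions of $\epsilon=z^q(1+O(z))$. None of them is fixed by $g_s^{\circ i}$ with $0<i<q$, since $0$ is a simple fixed point of $g_{s_0}^{\circ i}$. At these points, $G_s'(z)=1-qz^q(1+O(z))$. The removable singularity theorem now gives (1).

Suppose that $\epsilon$ is real, and write $y=z^q$. One application of $G_s$ changes $\log y$ by the small quantity $q\left(\epsilon-y(1+O(r))\right)$. Thus $|\arg y|$ decreases whenever it lies in $[\pi/8,\pi/4]$, and an orbit cannot leave $\Omega_j$ through its sides. If $\epsilon<0$, then $|y|$ decreases to zero, which proves (2).

If $\epsilon>0$, then $|y|$ increases for $|y|<\epsilon/2$ and decreases for $|y|>2\epsilon$. So for each $0<\tau\leq\epsilon/4$, the closed topological disk $\overline{\Omega_j}\cap\{|y|\geq\tau\}$ is mapped into its interior. The Schwarz lemma gives (3).
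\end{proof}

\section{Polynomials with Two Critical Values}\label{two}

Let $S$ have degree $d$ and exactly two critical values. These have $d+1$ preimages in total, so one of the preimages is not critical. After composing with affine maps on both sides, we may assume that $S(0)=0$, that $S'(0)=1$, and that $0$ is a critical value. Let $\widehat S$ be a monic centered conjugate of $S$, and consider the algebraic family
$$\cS=\left\{f_{t,c}(z)=t^d\widehat S(z/t)+c:\ (t,c)\in\C^2\right\},\qquad f_{0,c}=p_c.$$
The maps with $t\neq0$ are exactly the monic centered polynomials of the form $A\circ S\circ B$. We denote the critical values of $f_{t,c}$ by $u$ and $v$, where $u$ corresponds to the critical value $0$ of $S$. Since $u-v$ is a non-zero constant times $t^d$, the set of $(t,c)$ with $f_{t,c}\in\cC_d$ is bounded.

\begin{lemma}[One Free Critical Orbit]\label{onefree}
Suppose that $u$ is periodic under $f\in\cS$, with multiplier $\mu$. If $0<|\mu|<1$ or if $\mu$ is a root of unity, then $v$ lies in the immediate basin of the cycle of $u$, and $f\in\cC_d$. In the first case, $f$ is hyperbolic. In the second case, this cycle has exactly one cycle of petals, and $f$ has no other parabolic cycle.
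\end{lemma}

\begin{proof}
The immediate basin of an attracting cycle with non-zero multiplier contains a critical value with infinite orbit. The same holds for the immediate basin of each cycle of petals. The only such critical value available is $v$.
\end{proof}

\begin{definition}
Let $q\geq2$. A map $f\in\cS$ is \emph{admissible of type} $(k,q)$ if $u$ has period $k$ and multiplier $e^{2\pi i/q}$, and if $f^{\circ jk}(v)\to u$ as $j\to\infty$. We say that $f$ is \emph{attached} to a hyperbolic component $\cH$ of unicritical type if it is a limit in $\cS$ of maps $g\in\cH$ with $u(g)=a(g)$.
\end{definition}

\begin{proposition}[The Inductive Step]\label{step}
Let $f$ be admissible of type $(k,q)$. Then $f$ is attached to a hyperbolic component $\cH$ of unicritical type and period $kq$. For every large $q'$, there is an admissible map $f^{(q')}$ of type $(kq,q')$ attached to the same $\cH$. As $q'\to\infty$, these maps tend to $f$, and $u(f^{(q')})$ lies on the cycle bifurcating from $u(f)$.
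\end{proposition}

\begin{proof}
By Lemma~\ref{onefree}, we can apply \eqref{normal} to the family $f_{t,c}^{\circ k}$ at the continuation of the fixed point $u(f)$. Let $\delta(t,c)$ be the $z$-coordinate of the critical value $u(f_{t,c})$. Evaluating the exponent in \eqref{normal} at $z=\delta$ and setting it to zero gives one holomorphic equation
\begin{equation}\label{curve}
\epsilon=\delta^q(1+O(\delta))
\end{equation}
in two variables. It is satisfied at $f$. Hence it holds along a non-constant holomorphic disk of parameters $s\mapsto f_s$, where $s=0$ corresponds to $f$.

We claim that $\delta$ does not vanish identically on this disk. Otherwise $\epsilon$ would vanish too, and the disk would lie in the algebraic set
$$\left\{(t,c):\ f_{t,c}^{\circ k}(u)=u,\ \ (f_{t,c}^{\circ k})'(u)=e^{2\pi i/q}\right\}.$$
This set is bounded by Lemma~\ref{onefree}, and is therefore finite. This proves the claim.

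For small $s\neq0$, the point $u(f_s)$ thus lies on the bifurcating cycle and has period $kq$. Its multiplier $\mu(s)$ is non-constant and tends to $1$ as $s\to0$. After a change of parameter, $\mu(s)=\exp(-s^m)$ for some $m\geq1$. The set $\{|\mu|<1\}$ consists of $m$ sectors. By Lemma~\ref{onefree}, each sector is contained in a hyperbolic component.

We now select the right sector. Since $f$ is admissible, the orbit of $v$ under $f^{\circ kq}$ enters some $\Omega_j$. The same is true for $f_s$ when $s$ is small. By \eqref{curve}, we can write $\epsilon=\eta^q$, where $\eta=\delta(1+O(\delta))$ is holomorphic and non-constant in $s$. By the open mapping theorem, there are arbitrarily small $s\neq0$ for which $\eta(s)$ lies on the bisector of $\Omega_j$. For these, $\epsilon(s)>0$ and $\delta(s)\in\Omega_j$. Lemma~\ref{local}(3) shows that $u$ is attracting and that
\begin{equation}\label{conv}
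f_s^{\circ ikq}(v)\longrightarrow u\qquad\text{as }i\to\infty.
\end{equation}
As $v$ lies in the immediate basin of the cycle, it lies in the Fatou component of $u$. So $f_s$ is of unicritical type and period $kq$. Let $D$ be a sector containing such a parameter, and let $\cH$ be the corresponding hyperbolic component. Then $u=a(f_s)$ and \eqref{conv} hold for all $s\in D$.

For large $q'$, let $s'\in\partial D$ satisfy $-(s')^m=2\pi i/q'$, and put $f^{(q')}=f_{s'}$. Only the convergence condition in the definition of admissibility remains to be checked. By Lemma~\ref{onefree}, the orbit of $v$ under $f_{s'}^{\circ kq}$ converges to some point $x$ in the cycle of $u$, and there is one cycle of petals at $x$. Approach $s'$ within $D$ along the curve $-s^m=2\pi i/q'-\tau$, with $\tau\downarrow0$. By Lemma~\ref{local}(2), applied at $x$, the orbit of $v$ under $f_s^{\circ kq}$ converges to the continuation of $x$. Comparing with \eqref{conv} gives $x=u$.
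\end{proof}

For any $q_0\geq2$, a monic centered conjugate $f_0$ of $e^{2\pi i/q_0}S$ is admissible of type $(1,q_0)$, by Lemma~\ref{onefree}. Repeated use of Proposition~\ref{step} yields admissible maps $f_n$ of type $(k_n,q_n)$, with
$$k_0=1,\qquad k_{n+1}=k_nq_n.$$
It also yields hyperbolic components $\cH_n$ of unicritical type and period $k_n$. For $n\geq1$, the map $f_n$ is attached to both $\cH_n$ and $\cH_{n+1}$.

Once $f_n$ is fixed, we can take $f_{n+1}$ as close to it as we wish by choosing $q_{n+1}$ large. We always take the steps so small that
\begin{equation}\label{cascade}
f_n\longrightarrow f_\infty\in\cS,\qquad u(f_\infty)\neq v(f_\infty).
\end{equation}
We call such a sequence a \emph{cascade}.

\section{The Limiting Combinatorial Class}\label{limit}

Fix a cascade. For $n\geq1$, let $p_{c_n}$ be the center of $\cH_n$. Let $H_n\ni c_n$ be the corresponding hyperbolic component of $\cM_d$, and let $\theta_n^\pm$ be its characteristic angles.

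The only parabolic cycle of $f_m$ has ray period $k_{m+1}$. Hence every periodic angle of any other period is stable for $f_m$.

\begin{lemma}\label{satellite}
For $n\geq1$, the component $H_{n+1}$ is a satellite of $H_n$. In particular, $\lambda(H_n)\subset\lambda(H_{n+1})$.
\end{lemma}

\begin{proof}
By (D2) at $f_n$, the laminations $\lambda(H_n)$ and $\lambda(H_{n+1})$ agree on all periodic angles whose period differs from $k_{n+1}$. This applies to $\theta_n^\pm$, so $H_{n+1}\subset W(H_n)$ by (W1). By (W3), there is a satellite $H'$ of $H_n$ whose wake contains $H_{n+1}$ but not $H_n$. The two laminations disagree on the characteristic angles of $H'$, so $H'$ has period $k_{n+1}$.

If $H_{n+1}\neq H'$, then some satellite of $H'$ also has a wake containing $H_{n+1}$ but not $H_n$. Its period exceeds $k_{n+1}$, which is a contradiction.
\end{proof}

Whenever the rays of $f$ at angles $\theta_n^\pm$ land together, they cut the plane into two open sets. Let $V_n(f)$ be the one whose rays have the same angles as those on the side of $a(p_{c_n})$ for $p_{c_n}$.

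\begin{lemma}[Itineraries]\label{itinerary}
Let $m\geq n\geq1$. Suppose either that $f\in\cH_m$ and $z$ is a critical value of $f$, or that $f=f_m$ and $z=u(f_m)$. Then the rays at $\theta_n^\pm$ land at a common repelling point, and for all $i\geq0$,
\begin{equation}\label{itin}
f^{\circ i}(z)\in V_n(f)\quad\Longleftrightarrow\quad k_n\mid i.
\end{equation}
\end{lemma}

\begin{proof}
Bounded Fatou components do not meet closed rays. So for $f\in\cH_m$, the assertion is equivalent to \eqref{itin} for $z=a(f)$. By continuity, it holds on all of $\cH_m$ as soon as it holds at one point. For $m=n$, it follows from (W2).

The angles $\theta_n^\pm$ are stable for $f_m$, so their closed rays move continuously near $f_m$. They avoid the parabolic cycle of $u(f_m)$. Thus each of the points $f^{\circ i}(u)$, $0\leq i<k_{m+1}$, stays on a fixed side of these rays for $f\in\cS\cap\cC_d$ near $f_m$. Since $f_m$ is attached to $\cH_m$ and to $\cH_{m+1}$, the assertion passes from $\cH_m$ to $f_m$, and from $f_m$ to $\cH_{m+1}$.
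\end{proof}

The closures of consecutive components $\cH_n$ intersect. Therefore
$$\cF=\bigcap_{N\geq1}\overline{\bigcup_{n\geq N}\cH_n}$$
is a continuum in $\cC_d$. It contains $f_\infty$, and it contains $p_c$ for any accumulation point $c$ of $(c_n)$.

Let $f\in\cF$. It has finitely many parabolic cycles, so $\theta_n^\pm$ are stable for $f$ when $n$ is large. By (D2), these rays land at a common repelling point $\beta_n$. The points $\beta_n$ are pairwise distinct, because their ray periods differ.

We say that a point $z$ of the filled Julia set $K(f)$ \emph{follows the cascade} if, for all large $n$,
\begin{equation}\label{follows}
f^{\circ i}(z)\in\overline{V_n(f)}\ \text{ when }k_n\mid i,\qquad f^{\circ i}(z)\notin V_n(f)\ \text{ otherwise}.
\end{equation}
Passing to the limit in Lemma~\ref{itinerary}, we see that every critical value of $f$ follows the cascade.

\begin{lemma}\label{nocycle}
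If $z$ follows the cascade, its orbit does not converge to a cycle. In particular, $z$ is not eventually periodic.
\end{lemma}

\begin{proof}
Suppose that the orbit converges to a cycle of period $p$. Choose $n$ large, with $k_n>p$ and with $\beta_n$ not on the cycle. Then the cycle avoids $\partial V_n(f)$. For a large multiple $i$ of $k_n$, the points $f^{\circ i}(z)$ and $f^{\circ(i+p)}(z)$ are close to the same point of the cycle. So both lie in $V_n(f)$, or both lie outside its closure. Either case contradicts \eqref{follows}.
\end{proof}

\begin{proposition}[A Single Class]\label{class}
Every $f\in\cF$ has only repelling cycles, and $\lambda(f)=\bigcup_n\lambda(H_n)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{nocycle}, $f$ has no attracting or parabolic cycle and no eventually periodic critical point. Hence every rational angle is stable for $f$. The formula for $\lambda(f)$ follows from (D2) and Lemma~\ref{satellite}.

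Suppose that $f$ has a Cremer point or a Siegel disk, of period $p$. Let $z$ be the Cremer point, or a boundary point of the Siegel disk that is not eventually periodic. Then $z$ lies in the closure of the orbit of a critical value $w$ \cite[\S11]{Mi1}. Fix a large $n$ with $k_n>p$. Replacing $z$ by an iterate, we may assume that it lies in the closure of $\{f^{\circ ik_n}(w):i\geq0\}$. Then $z\in\overline{V_n(f)}$ and $f^{\circ p}(z)\notin V_n(f)$.

Neither of these points equals $\beta_n$, so $\partial V_n(f)$ separates them. But they coincide, or lie on the boundary of one bounded Fatou component. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shabat}]
By \eqref{cascade}, the map $f_\infty$ has the form $A\circ S\circ B$. Both $f_\infty$ and $p_c$ belong to $\cF$. The theorem follows from Proposition~\ref{class} and Lemma~\ref{satellite}.
\end{proof}

\section{A Persistent Postcritical Set}\label{persistent}

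From now on, $d\geq3$ and $S(z)=z(1+z)^{d-1}$. We unfold the critical point $-1$. For $\rho$ near $1$ and $b=(b_2,\dots,b_{d-1})$ near $0\in\C^{d-2}$, put
$$h_{\rho,b}(z)=\rho\int_0^z(1+d\zeta)\prod_{j=2}^{d-1}\bigl(1+(1+b_j)\zeta\bigr)\,\mathrm{d}\zeta.$$
Then $h_{\rho,0}=\rho S$. Let $v_1$ be the critical value at $-1/d$, and for $j\geq2$ let $v_j$ be the critical value at $-1/(1+b_j)$.

We choose a monic centered conjugate of $h_{\rho,b}$ depending holomorphically on $(\rho,b)$. This assignment is finite-to-one, since $(\rho,b)$ can be recovered from a choice of fixed point and an ordering of the critical points. If $q_0$ is large and the steps are small, then the maps of a cascade correspond to parameters near $(e^{2\pi i/q_0},0)$ with $b_2=\dots=b_{d-1}$. For them, $v_1=v$ and $v_2=\dots=v_{d-1}=u$. We work in these coordinates from now on.

\subsection{Near-parabolic Renormalization}
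Let $P(z)=z(1+z)^2$. Inou and Shishikura specify a smooth Jordan domain $V$, containing $0$ and the critical point $-1/3$, whose closure lies in $\C\setminus(-\infty,-1]$. For $\nu\neq0$, let $\IS_\nu$ be the class of maps
$$\nu\cdot P\circ\phi^{-1}:\phi(V)\to\C,$$
where $\phi$ is univalent on $V$, has a quasiconformal extension, and satisfies $\phi(0)=0$ and $\phi'(0)=1$. Each such map has exactly one critical point.

We use the following result. It is proved in \cite[Main Theorems~1 and~2]{IS}; for renormalization at the second fixed point, see \cite{CS}.

\begin{theorem}[Inou--Shishikura, Cheraghi--Shishikura]\label{IS}
There exists $r_0>0$ with the following properties.
\begin{enumerate}
\item If $g\in\IS_1$, then $g''(0)\neq0$. The critical orbit of $g$ stays in the domain of $g$, is infinite, and converges to $0$.
\item If $g\in\IS_\nu$ and $0<|\nu-1|<r_0$, then $g$ has a unique non-zero fixed point $\sigma(g)$ in a fixed neighborhood of $0$, and $\sigma(g)\to0$ as $\nu\to1$. Suppose that $y\in\{0,\sigma(g)\}$ has multiplier $e^{2\pi i\alpha}$, where $0<|\alpha|<r_0$ and $|\arg\alpha|<\pi/8$. Then the near-parabolic renormalization $\mathcal{R}_yg$ is defined, depends continuously on $g$, and belongs to $\IS_{\exp(-2\pi i/\alpha)}$.
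\end{enumerate}
\end{theorem}

Here $\mathcal{R}_yg$ is the return map of $g$ to a strip joining $0$ to $\sigma(g)$, whose sides are glued by $g$. The resulting cylinder is identified conformally with $\C^*$, so that $y$ corresponds to the origin. The critical value of $\mathcal{R}_yg$ is the projection of a point on the critical orbit of $g$. Near the origin, $\mathcal{R}_yg$ is the first return map of $g$ to a sector with vertex $y$. We need two consequences of this description.

\begin{itemize}
\item[(R1)] If the critical orbit of $\mathcal{R}_yg$ stays in its domain and is infinite, then the same holds for $g$.
\item[(R2)] If $\alpha=1/q$, the petals of $\mathcal{R}_yg$ at $0$ correspond bijectively to the cycles of petals of $g$ at $y$. When $g$ is perturbed, the fixed point $\sigma(\mathcal{R}_yg)$ is the projection of the cycle of period $q$ bifurcating from $y$. The projection conjugates the germ of $g^{\circ q}$ at a point of this cycle to the germ of $\mathcal{R}_yg$ at $\sigma(\mathcal{R}_yg)$.
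\end{itemize}

\begin{lemma}[Entering the Class]\label{enter}
There is an open ball $B\subset\C^{d-2}$ centered at $0$ such that, for $b$ near $\overline B$, a linear conjugate of $h_{\rho,b}$ restricts to a map $g_0\in\IS_\rho$. This map depends continuously on $(\rho,b)$, and its critical value corresponds to $v_1$.
\end{lemma}

\begin{proof}
Conjugate $h_{1,b}$ linearly to a map $\widetilde h_b$ for which $v_1$ becomes $P(-1/3)=-4/27$. The polynomial $\widetilde h_0$ is real and has two real critical points. The preimage of $\mathbb{R}$ divides the upper half-plane into $d$ regions, each mapped conformally onto a half-plane. One dividing curve starts at the simple critical point over $-4/27$, and the other $d-2$ start at the critical point over $0$. For $P$, the picture is the same with three regions.

Match the three regions of $P$ with the first three regions of $\widetilde h_0$, counted from the positive real axis. The resulting branches of $\widetilde h_0^{-1}\circ P$ agree along the dividing curves. By reflection, they define a univalent map $\phi_0$ on $\C\setminus(-\infty,-1]$ with $\widetilde h_0\circ\phi_0=P$ and $\phi_0(0)=0$.

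The only critical point of $P$ on $\overline V$ is simple, and the corresponding critical value of $\widetilde h_b$ does not depend on $b$. So for small $b$, the equation $\widetilde h_b\circ\phi_b=P$ has a univalent solution close to $\phi_0$ on a neighborhood of $\overline V$. It satisfies $\phi_b(0)=0$ and $\phi_b'(0)=1$. Take $g_0=\rho\cdot P\circ\phi_b^{-1}$.
\end{proof}

\subsection{Parabolic Hypersurfaces of Uniform Size}
The essential point of the next statement is that the ball $B$ does not depend on $n$.

\begin{proposition}\label{graphs}
If the integers $q_n$ are chosen successively large enough, there are functions $\rho_n$, each holomorphic near $\overline B$, with the following properties. They converge uniformly on $\overline B$ to a function $\rho_\infty$ with $|\rho_\infty-1|\leq1/2$. The graph $\Sigma_n=\{(\rho_n(b),b):b\in\overline B\}$ contains $f_n$. For every map in $\Sigma_n$, the orbit of $v_1$ is bounded and infinite.
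\end{proposition}

\begin{proof}
We construct $\Sigma_n$ by induction, so that the following hold on a neighborhood of it.
\begin{itemize}
\item[(a)] There is a holomorphically varying point $x_n$ of period $k_n$, with $x_n(f_n)=u(f_n)$. Its multiplier $\mu_n$ satisfies $\mu_n=e^{2\pi i/q_n}$ and $\partial\mu_n/\partial\rho\neq0$ on $\Sigma_n$.
\item[(b)] With $y_0=0$ and $y_j=\sigma(g_j)$ for $j\geq1$, the maps $g_{j+1}=\mathcal{R}_{y_j}g_j$ are defined for $0\leq j\leq n$.
\item[(c)] The germ of $g_n$ at $y_n$ is conformally conjugate to the germ of $h_{\rho,b}^{\circ k_n}$ at $x_n$. The conjugacy can locally be chosen to depend continuously on the parameter.
\end{itemize}
For $n=0$, take $\rho_0\equiv e^{2\pi i/q_0}$ and $x_0=0$, with $q_0$ large.

Assume (a)--(c) at level $n$. On $\Sigma_n$ we have $g_{n+1}\in\IS_1$. By Theorem~\ref{IS}(1) and repeated use of (R1), the critical orbit of $g_0$ is infinite and stays in the bounded domain of $g_0$. This proves the assertion about $v_1$.

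Moreover, $g_{n+1}$ has a single petal. By (R2) and (c), there is exactly one cycle of petals at $x_n$, at every point of $\Sigma_n$. So Lemma~\ref{local}(1) applies along all of $\Sigma_n$. The multiplier $\mu_{n+1}$ of the bifurcating cycle is holomorphic near $\Sigma_n$ and equals $1$ on it. By (a), we have $\partial\mu_{n+1}/\partial\rho\neq0$ on $\Sigma_n$.

We apply the implicit function theorem along the compact set $\Sigma_n$. For large $q_{n+1}$, the nearby solutions of $\mu_{n+1}=e^{2\pi i/q_{n+1}}$ form the graph of a function $\rho_{n+1}$, holomorphic near $\overline B$. As $q_{n+1}\to\infty$, this function tends uniformly to $\rho_n$. By Proposition~\ref{step}, its graph contains $f_{n+1}$. Since $B$ is simply connected and the multiplier is not $1$, the periodic point $u(f_{n+1})$ continues to a holomorphic function $x_{n+1}$ near $\Sigma_{n+1}$. This gives (a).

Near $\Sigma_{n+1}$, the multiplier $\mu_n$ is close to $e^{2\pi i/q_n}$ but different from it. Hence $g_{n+1}\in\IS_\nu$ with $\nu$ close to $1$ and $\nu\neq1$. By (R2) and (c), the germ of $g_{n+1}$ at $\sigma(g_{n+1})$ is conjugate to the first return germ of the bifurcating cycle. This gives (c) at level $n+1$. In particular, the multiplier of $\sigma(g_{n+1})$ is $\mu_{n+1}$, so Theorem~\ref{IS}(2) gives (b).

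Finally, we choose each $q_{n+1}$ so large that $\sum_n\sup_{\overline B}|\rho_{n+1}-\rho_n|$ is small.
\end{proof}

For such a cascade, write $F_b=h_{\rho_\infty(b),b}$, and denote its critical values by $v_j(b)$. We have $f_\infty=F_{b_\infty}$, where $b_\infty$ can be made arbitrarily close to $0$. Let $Z$ be the closure of the orbit of $v$ under $f_\infty$. Fix $R>0$, independent of the cascade, such that $K(h_{\rho,b})\subset\{|z|\leq R\}$ whenever $|\rho-1|\leq1/2$ and $b\in\overline B$.

\begin{corollary}[Holomorphic Motion]\label{motion}
There is a holomorphic motion $\iota_b:Z\to K(F_b)$ over $B$, based at $b_\infty$, such that $\iota_b(v)=v_1(b)$ and $\iota_b\circ f_\infty=F_b\circ\iota_b$. Each function $b\mapsto\iota_b(z)$ is either zero-free or identically zero.
\end{corollary}

\begin{proof}
Each function $w_i(b)=F_b^{\circ i}(v_1(b))$ is the uniform limit of the corresponding functions on $\Sigma_n$. So it is bounded by $R$. For $i\neq j$, Proposition~\ref{graphs} and Hurwitz's theorem show that $w_i-w_j$ is zero-free or identically zero. Lemma~\ref{nocycle}, applied at $b_\infty$, excludes the second case.

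Thus the orbit of $v$ moves holomorphically. By the $\lambda$-lemma \cite{MSS}, the motion extends to a jointly continuous holomorphic motion of $Z$. Since $0$ is a fixed point, no $w_i$ vanishes. Hurwitz's theorem then gives the last assertion.
\end{proof}

\section{Moving the Critical Values}\label{moving}

\subsection{A Continuum in the Postcritical Set}

\begin{lemma}\label{hair}
If the $q_n$ are chosen successively large enough, then $Z$ contains a continuum $\Gamma$ joining $u(f_\infty)$ to $v(f_\infty)$, all of whose points follow the cascade.
\end{lemma}

\begin{proof}
Let $U_m$ be the Fatou component of $f_m$ containing $v$. It has period $k_{m+1}$, and $u\in\partial U_m$. Consider the compact set
$$\Gamma_m=\left\{f_m^{\circ jk_{m+1}}(v):j\geq0\right\}\cup\{u\}\subset U_m\cup\{u\}.$$
Finitely many of these iterates are $1/m$-dense in $\Gamma_m$. After $f_m$ has been chosen, we require all later maps to lie in a closed neighborhood of $f_m$ on which these finitely many iterates move by at most $1/m$. Let $\Gamma$ be a Hausdorff limit of a subsequence of $(\Gamma_m)$. Then $\Gamma\subset Z$, and $\Gamma$ contains $u(f_\infty)$ and $v(f_\infty)$.

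Let $n\leq m$. Each iterated image of the connected set $U_m\cup\{u\}$ avoids $\partial V_n(f_m)$. By Lemma~\ref{itinerary}, every point of $\Gamma_m$ therefore satisfies \eqref{itin}. Passing to the limit, every point of $\Gamma$ follows the cascade.

It remains to show that $\Gamma$ is connected. The critical point over $u$ lies in the Julia set of $f_m$. So the first return map of $U_m$ has degree two, with critical value $v$. All parabolic basins of degree two are conformally conjugate \cite[Expos\'e~IX]{DH1}. By the Schwarz lemma, consecutive iterates in $\Gamma_m$ are thus at uniformly bounded hyperbolic distance in $U_m$. By the Koebe theorem, their Euclidean distance is at most a constant times the radius $r_m$ of the largest disk in $K(f_m)$.

By Proposition~\ref{class}, the set $K(f_\infty)$ has empty interior. Filled Julia sets are upper semicontinuous, so $r_m\to0$. Hence any two points of $\Gamma_m$ are joined by a chain in $\Gamma_m$ whose steps tend to zero uniformly as $m\to\infty$. It follows that $\Gamma$ is connected.
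\end{proof}

\subsection{The Dimension of the Class}
Let $B'=\frac12B$. We fix two constants before choosing the cascade.

Let $\Psi(b)\in\C^{d-2}$ be the vector of the critical values $v_2,\dots,v_{d-1}$ of $h_{1,b}$. We claim that $\Psi$ vanishes only at $b=0$. Indeed, suppose that $\Psi(b)=0$, and that $\ell$ of the points $-1/(1+b_j)$ are distinct. Then they account for $d-2+\ell$ non-zero roots of $h_{1,b}$, counted with multiplicity. So $\ell=1$, and $h_{1,b}(z)=z(1+(1+b_2)z)^{d-1}$. Its remaining critical point is $-1/d$, which forces $b=0$. Therefore
$$\eta:=\tfrac12\min_{\partial B'}\|\Psi\|>0.$$

By the theorems of Montel and Hurwitz, there is $\delta>0$ with the following property. If a zero-free holomorphic function on $B$ is bounded by $R$ and has modulus less than $\delta$ at some point of $B'$, then it has modulus less than $\eta/d$ on all of $\overline{B'}$.

\begin{proof}[Proof of Theorem~\ref{main}]
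Choose a cascade satisfying Proposition~\ref{graphs} and Lemma~\ref{hair}, with $b_\infty\in B'$ and $|u(f_\infty)|<\delta$. This is possible because $b=0$ and $u=0$ at $f_0$, and each of our requirements only asks that the next $q_n$ be large.

The continuum $\Gamma$ is non-degenerate by \eqref{cascade}. So it has a non-degenerate subcontinuum $\Gamma_0\subset\{|z|<\delta\}$ containing $u(f_\infty)$. Define
$$E=\left\{b\in\overline{B'}:\ v_j(b)\in\iota_b(\Gamma_0)\ \text{ for }2\leq j\leq d-1\right\},$$
$$\pi:E\to\Gamma_0^{\,d-2},\qquad\pi(b)=\left(\iota_b^{-1}(v_j(b))\right)_{j=2}^{d-1}.$$
The set $E$ is compact and contains $b_\infty$, and $\pi$ is continuous.

\smallskip
\noindent\textbf{Step 1: $\pi$ is open, onto, and finite-to-one.}\quad
The fiber of $\pi$ over $(z_j)$ is the zero set in $\overline{B'}$ of the holomorphic map
$$b\longmapsto\rho_\infty(b)\Psi(b)-\left(\iota_b(z_j)\right)_{j=2}^{d-1}.$$
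On $\partial B'$, the first term has norm at least $\eta$. The second has norm less than $\eta$, by Corollary~\ref{motion} and the choice of $\delta$. So the zero set is a compact analytic subset of $B'$, and is therefore finite. It is non-empty by Rouch\'e's theorem in several variables, since $\Psi$ has an isolated zero at $0$. The same theorem shows that each zero persists when $(z_j)$ is perturbed. Hence $\pi$ is open.

\smallskip
\noindent\textbf{Step 2: The dimension.}\quad
Since $\Gamma_0^{\,d-2}$ is connected, $\pi$ maps every non-empty open and closed subset of $E$ onto it. By compactness, the same holds for every connected component of $E$. The fibers are finite, so $E$ has finitely many components. Let $E_0$ be the one containing $b_\infty$. Then $\pi|_{E_0}$ is again open, onto, and finite-to-one. Let $\cE$ be the set of monic centered conjugates of the maps $F_b$ with $b\in E_0$, in the normalization fixed in Section~\ref{persistent}. It is a continuum.

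We use three classical facts about compact metric spaces. A product of $m$ non-degenerate continua has dimension at least $m$ \cite{Hu}. An open finite-to-one surjection does not raise dimension, and a continuous finite-to-one surjection does not lower it \cite[\S1.12]{En}. Consequently,
$$\dim\cE\ \geq\ \dim E_0\ \geq\ \dim\Gamma_0^{\,d-2}\ \geq\ d-2.$$
This proves (2).

\smallskip
\noindent\textbf{Step 3: The lamination is constant.}\quad
Let $b\in E_0$. Every critical value of $F_b$ has the form $\iota_b(z)$ with $z\in\Gamma$. Hence $\cE\subset\cC_d$. Suppose that the orbit of such a critical value converges to a cycle of period $p$. The holomorphic functions
$$b'\longmapsto\iota_{b'}\bigl(f_\infty^{\circ(i+p)}(z)\bigr)-\iota_{b'}\bigl(f_\infty^{\circ i}(z)\bigr),\qquad i\geq0,$$
are uniformly bounded on $B$. They are zero-free, because $z$ has an infinite orbit by Lemma~\ref{nocycle}. They tend to $0$ at $b$, so by the theorems of Montel and Hurwitz they tend to $0$ at $b_\infty$. Since $f_\infty^{\circ p}$ has finitely many fixed points, the orbit of $z$ then converges to a cycle. This contradicts Lemma~\ref{nocycle}.

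Thus no map in $\cE$ has a parabolic cycle or an eventually periodic critical point. Every rational angle is therefore stable at every point of $\cE$. By (D2) and the connectedness of $\cE$, all its maps have lamination $\lambda(f_\infty)$.

\smallskip
\noindent\textbf{Step 4: All cycles are repelling.}\quad
Let $N\geq1$. By Proposition~\ref{class}, the map $f_\infty^{\circ N}$ has $d^N$ distinct repelling fixed points. By (D1), the lamination $\lambda(f_\infty)$ has $d^N$ classes of periodic angles that are invariant under multiplication by $d^N$. For $f\in\cE$, these classes land at $d^N$ distinct fixed points of $f^{\circ N}$, that is, at all of them. As $f$ has no parabolic cycle, these points are repelling.

Let $c$ be an accumulation point of $(c_n)$. The continua $\cE$ and $\cF$ meet at $f_\infty$, and $p_c\in\cF$. Together with Proposition~\ref{class} and Lemma~\ref{satellite}, this proves (1) and (4).

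\smallskip
\noindent\textbf{Step 5: Conjugacy classes are finite.}\quad
For $b\in E_0$, all critical values of $F_b$ lie in its Julia set. They are the points with fewer than $d$ preimages, so every conjugacy between Julia sets maps critical values to critical values.

Suppose that infinitely many maps $F_b$, $b\in E_0$, are conjugate on their Julia sets to one of them, say $F$. Choose a conjugacy for each. It sends $(v_1(b),\dots,v_{d-1}(b))$ to one of finitely many tuples of critical values of $F$. So there is an infinite set of parameters such that any two of them, $b$ and $b'$, admit a conjugacy $\psi$ with $\psi(v_j(b))=v_j(b')$ for all $j$.

Then $\psi\circ\iota_b=\iota_{b'}$ on the orbit of $v$, and by continuity on all of $Z$. It follows that $\pi(b)=\pi(b')$. This contradicts the finiteness of the fibers of $\pi$, and proves (3).
\end{proof}

\end{document}
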